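# The optimal dimension of compact manifold models after inverting primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a proper subring of $\mathbb Q$, and let $p$ be the least prime not invertible in $R$. We show that every finite connected complex of dimension $d\ge3$ is $R$-equivalent to a compact manifold of dimension $d+2+\lceil (d-2)/(p-1)\rceil$. This is optimal for every $d$ and $R$. Over $\mathbb Q$ the optimal dimension is $d+3$.

## 1. Introduction

Let $R\subseteq\mathbb Q$ be a subring. A map of connected spaces is an *$R$-equivalence* if it is an isomorphism on $\pi_1$ and on the $R$-homology of universal covers. A connected space is *$R$-aspherical* if its universal cover is $R$-acyclic. Manifolds may have boundary.

**Previous results.** Every finite $d$-complex is homotopy equivalent to a compact $2d$-manifold (Stallings [St1], Wall [W2]). Bestvina, Kapovich and Kleiner [BKK] showed that $2d$ is optimal for the classifying space of $F_2^d$, the product of $d$ free groups of rank two.

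Avramidi [Av] proved that a *duality group* of dimension $d\ge3$ with finite classifying space is the fundamental group of a compact $\mathbb Q$-aspherical $(d+3)$-manifold. He asked whether the duality hypothesis is necessary. He also observed that only finitely many primes need to be inverted, without specifying them. I know of no later improvement of his theorem.

**New results.** Let $d\geq 3$. If $R\ne\mathbb Q$ and $p$ is the least prime not invertible in $R$, put
$$n_R(d)=d+2+\Big\lceil\frac{d-2}{p-1}\Big\rceil .$$
Put $n_{\mathbb Q}(d)=d+3$.

**Theorem A.** For every finite connected complex $K$ of dimension at most $d$ there is an $R$-equivalence $M\to K$, where $M$ is a compact smooth parallelizable manifold of dimension $n_R(d)$. Moreover $\partial M$ is connected and $\pi_1\partial M\to\pi_1M$ is an isomorphism.

**Theorem B.** Every compact $R$-aspherical topological manifold with fundamental group $F_2^d$ has dimension at least $n_R(d)$.

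These theorems improve Avramidi's in three ways.

1. The duality hypothesis is removed, which answers his question. Asphericity is not needed either.
2. Dimension $d+3$ is already attained over $\mathbb Z[1/(d-2)!]$. Every prime $\le d-2$ must be inverted for this, and dimension $d+2$ is in general impossible even over $\mathbb Q$.
3. The optimal dimension is found for every $R$. The case $p=2$ is the classical value $2d$.

Optimality always refers to compact manifolds, the class constructed in [Av]. No lower bound is claimed for open manifolds. Section 6 gives two applications.

**Method.** As in [Av], we construct a candidate boundary and then do surgery. Stably, the boundary is given by Klein's dualizing spectrum [K1, K2]. We desuspend it using self-maps that act with different weights on different obstructions, an idea from rational homotopy theory [Su]. Proposition 4 is closely related to Heuts's comparison of spaces with spectral Lie algebras in a range [He]. In the optimal dimension one obstruction survives the weight argument, and we cancel it with Whitehead products. Theorem B comes from applying the Steenrod identity $P^0=\mathrm{id}$ to the loop space of the boundary, or an elementary analogue to its fundamental group.

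## 2. A surgery criterion

### Parametrized spectra

All limits, colimits and diagrams are meant in the homotopy coherent sense. For a connected space $B$ with base point $b$, let $\mathrm{Sp}_B=\mathrm{Fun}(B,\mathrm{Sp})$. This is the category of modules over $\mathbb S[\Omega B]$. A *$j$-cell* is a free module $\Sigma^j\mathbb S[\Omega B]$.

For a space $Y$ over $B$, write $[Y]$ for its fibrewise suspension spectrum, with a disjoint section added. Write $[Y,Y']$ for the cofibre of $[Y']\to[Y]$.

A finite module $\mathcal A$ has an $\mathbb S[\Omega B]$-linear dual $\mathcal A^\vee$, with one $(-j)$-cell for each $j$-cell of $\mathcal A$. It satisfies
$$\mathrm{map}(\mathcal A,\mathcal F)\simeq\operatorname{colim}_B(\mathcal A^\vee\wedge\mathcal F).\tag{1}$$
Duality is exact and commutes with pushforward along maps of base spaces.

We use Poincaré–Lefschetz duality in the following form [MS, Chapter 18]. Let $W$ be a compact stably framed $n$-manifold over $B$, with $\partial W=U\cup_JU'$. Then
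$$[U,J]\simeq\Sigma^{n-1}[U]^\vee,\qquad [W,U']\simeq\Sigma^n[W,U]^\vee .\tag{2}$$
Under these equivalences, $[U,J]\to[W,U']$ is, up to sign, $\Sigma^n$ of the dual of the connecting map $[W,U]\to\Sigma[U]$.

A subscript $R$ denotes localization.

### Surgery

We use Wall's $\pi$–$\pi$ theorem [W3, Theorem 3.3] with coefficients in $R$; see [An, Chapter 5] and [TW]. Its rational case is the surgery input of [Av].

**Local $\pi$–$\pi$ theorem.** *Let $(K,X)$ be a pair of finite connected complexes with $\pi_1X\xrightarrow{\cong}\pi_1K=\pi$. Let $h:(N,\partial N)\to(K,X)$ be a map from a compact stably framed $n$-manifold, $n\ge6$. Suppose that*
$$\cap\, h_*[N]:H^*(K;A)\to H_{n-*}(K,X;A)$$
*is an isomorphism for all $R\pi$-modules $A$. Then $h$ is framed bordant to a map $(M,\partial M)\to(K,X)$ that is an $R$-equivalence on $M$ and on $\partial M$.*

**Lemma 1.** Let $X$ be connected with finitely presented fundamental group $\pi$. Suppose $C_*(X;R\pi)$ is equivalent to a complex of finitely generated free modules in degrees $0,\dots,\ell$, where $\ell\ge3$. Then there is an $R$-equivalence $X'\to X$ with $X'$ finite of dimension at most $\ell$.

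*Proof.* This is the argument of [W1]. Start with a presentation complex $X'\to X$. The lowest nonzero module $H_j(X,X';R\pi)$ is finitely generated. It equals $\pi_j(X,X')\otimes R$, by the Hurewicz theorem for the localized universal covers. So it can be killed by attaching finitely many $j$-cells.

Do this for $2\le j<\ell$. The remaining relative homology lies in degree $\ell$ and is stably free. Wedge on $(\ell-1)$-spheres to make it free. Then attach $\ell$-cells along a basis, rescaled by units of $R$ so that it comes from $\pi_\ell(X,X')$. ∎

**Lemma 2.** Let $K$ be finite and let $X\to K$ be a $\pi_1$-isomorphism of connected spaces. Suppose that $[K,X]_R\simeq\Sigma^n[K]^\vee_R$ in $\mathrm{Sp}_K$, where $n\ge6$ and $n>\dim K$. Then the conclusion of Theorem A holds with $\dim M=n$.

*Proof.* The hypothesis gives $C_*(K,X;R\pi)\simeq C^{n-*}(K;R\pi)$. So Lemma 1 provides an $R$-equivalence $X'\to X$ with $X'$ finite.

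Under (1), the identity of $[K]$ gives a class
$$\mu\in\pi_n^s(K,X)\otimes R=\pi_n^s(K,X')\otimes R .$$
Take $\mathcal F$ in (1) to be the Eilenberg–Mac Lane system of an $R\pi$-module $A$. This shows that cap product with the Hurewicz image of $\mu$ is an isomorphism $H^*(K;A)\to H_{n-*}(K,X';A)$.

A multiple of $\mu$ by a unit of $R$ is integral, and so is represented by a framed manifold $(N,\partial N)\to(K,X')$. Apply the local $\pi$–$\pi$ theorem. A connected stably parallelizable manifold with nonempty boundary is parallelizable. ∎

## 3. Desuspension

In this section $p$ is an odd prime, $(p-1)!$ is invertible in $R$, $r\ge2$, and
$$c=p(r-1)+1 .$$

We use the following facts about the Goodwillie tower of the identity [G, Jo], for an $(r-1)$-connected pointed space $Y$.

* $P_1Y=QY=\Omega^\infty\Sigma^\infty Y$, and $Y\to P_iY$ is $\big((i+1)(r-1)+1\big)$-connected.
* There are natural fibre sequences $P_iY\to P_{i-1}Y\to\Omega^\infty\Sigma\mathbb D_iY$, where $\mathbb D_iY=(\partial_i\wedge Y^{\wedge i})_{h\Sigma_i}$. Nonequivariantly, $\partial_i$ is a finite wedge of $(1-i)$-spheres.

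Say that a self-map $\phi$ has *weight* $\lambda\in\mathbb Z$ if $\Sigma^\infty\phi\simeq\lambda\cdot\mathrm{id}$. If $Y$ is $R$-local and $i<p$, then $\pi_*\mathbb D_iY$ is the module of coinvariants of $\pi_*(\partial_i\wedge Y^{\wedge i})$. Hence
$$\text{a map of weight }\lambda\text{ acts on }\pi_*\mathbb D_iY\text{ by }\lambda^i\qquad(i<p).\tag{3}$$

Put $a(\lambda)=\prod_{i=2}^{p-1}(\lambda-\lambda^i)$ and $\lambda_1=2$. Choose a positive integer $\lambda_2$ that is a primitive root modulo every prime $\ell\ge p$ dividing $a(\lambda_1)$. No such $\ell$ divides $a(\lambda_2)$. Therefore
$$a(\lambda_1)R+a(\lambda_2)R=R.\tag{4}$$

Let $\Phi$ and $\Psi$ be the fibres of $Y\to QY$ and $Y\to P_{p-1}Y$. Let $I_j$ be the image of $\pi_j\Psi\to\pi_j\Phi$. Since $\pi_j\Phi=\pi_{j+1}(QY,Y)$, the relative Whitehead product gives a natural bilinear pairing
$$[\ ,\ ]:\pi_j\Phi\times\pi_rY\to\pi_{j+r-1}\Phi .$$
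Up to sign, it lifts the Whitehead product of $Y$.

**Lemma 3.** Let $Y$ be $(r-1)$-connected and $R$-local.

(a) $I_j=0$ for $j<c$.

(b) If $\phi$ has weight $\lambda$, then $\prod_{i=2}^{p-1}(\phi_*-\lambda^i)$ annihilates $\pi_j\Phi/I_j$.

(c) Every element of $I_c$ is a sum of products $[w,x]$ with $w\in\pi_{c-r+1}\Phi$ and $x\in\pi_rY$.

*Proof.* Part (a) is the connectivity estimate.

For (b), the group $\pi_j\Phi/I_j$ embeds in $\pi_j$ of the fibre of $P_{p-1}Y\to P_1Y$. The latter group has a natural filtration with one subquotient of $\pi_j\mathbb D_iY$ for each $2\le i<p$. Apply (3).

For (c), the connectivity estimates give natural isomorphisms
$$\pi_c\Psi\cong\pi_c\mathbb D_pY\cong\big(\pi_{1-p}\partial_p\otimes(\pi_rY)^{\otimes p}\big)_{\Sigma_p},$$
whether or not $Y$ is local. By naturality it suffices to treat the image $\zeta\in\pi_c\Phi$ of an element $\xi\otimes x_1\otimes\dots\otimes x_p$, where $Y$ is a wedge of $p$ copies of $S^r$ and the $x_i$ are the inclusions.

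Let $\epsilon_i:Y\to Y$ collapse the $i$th sphere. The idempotent $\epsilon=\prod_i(1-\epsilon_{i*})$ acts on the homotopy sequence of $\Phi\to Y\to QY$. It kills $\pi_*QY$ and fixes $\zeta$. In particular, $\epsilon\pi_c\Phi\to\epsilon\pi_cY$ is an isomorphism.

By Hilton's theorem [Hi], $\epsilon\pi_cY$ is spanned by the iterated Whitehead products containing each $x_i$ exactly once. By the Jacobi identity, it is spanned by those of the form $[w',x_i]$. Here $w'$ is a Whitehead product of length $p-1\ge2$, so it is stably trivial.

Lift $w'$ to $\pi_{c-r+1}\Phi$, working in the wedge of the other $p-1$ spheres. Apply $\prod_{j\ne i}(1-\epsilon_{j*})$ to this lift and call the result $w$. Then $[w,x_i]$ lies in $\epsilon\pi_c\Phi$ and maps to $\pm[w',x_i]$. So such products span $\epsilon\pi_c\Phi$, which contains $\zeta$. ∎

**Proposition 4.** Let $\mathcal E\in\mathrm{Sp}_B$ have finitely many cells, all of dimension between $r$ and $c$. Then there is a functor $V$ from $B$ to $(r-1)$-connected $R$-local pointed spaces with $\Sigma^\infty V\simeq\mathcal E_R$. It has self-maps $\phi_1,\phi_2$ such that $\Sigma^\infty\phi_t\simeq\lambda_t\cdot\mathrm{id}$ in $\mathrm{Sp}_B$.

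*Proof.* Let the monoid $\mathbb N^2$ act on the pointed circle by $z\mapsto z^{\lambda_1}$ and $z\mapsto z^{\lambda_2}$. Call the result $S^1(1)$. Put
$$S^j(1)=S^1(1)\wedge S^{j-1},\qquad \mathcal F(1)=S^1(1)\wedge\Sigma^{-1}\mathcal F .$$
The functor $\mathcal F\mapsto\mathcal F(1)$ is exact.

Let $\mathcal E^j$ be the $j$-skeleton. Starting from $V^{r-1}=*$, we construct objects $V^j$ with a monoid action, together with equivariant equivalences $\Sigma^\infty V^j\simeq\mathcal E^j_R(1)$. For $j<c$ the acting monoid is $\mathbb N^2$. For $j=c$ it is the free monoid on the same two generators.

Suppose $V^j$ is constructed, with $j<c$, and let $Y=V^j(b)$. Applying $(1)$ as a twist to the attaching map of a $(j+1)$-cell of $\mathcal E$ gives an equivariant map $S^j(1)\to QY$. It suffices to lift each of these maps equivariantly to $Y$. We can then attach free cells along the induced maps $\Omega B_+\wedge S^j(1)\to Y$ and localize fibrewise to obtain $V^{j+1}$.

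A space of equivariant maps for $\mathbb N^2$ is obtained from the underlying mapping space by two successive homotopy equalizers. For the free monoid, a single homotopy equalizer suffices.

For $2\le i<p$, consider the spectrum of equivariant maps $S^j(1)\to\Sigma\mathbb D_iY$. It is the total fibre of two commuting endomorphisms of the underlying mapping spectrum. By (3), these act on homotopy groups by $\lambda_1^i-\lambda_1$ and $\lambda_2^i-\lambda_2$. So the total fibre is $R$-local and vanishes after inverting either $a(\lambda_1)$ or $a(\lambda_2)$. By (4) it is contractible. Thus our map lifts equivariantly to $P_{p-1}Y$.

The map $\mathrm{Map}_*(S^j,Y)\to\mathrm{Map}_*(S^j,P_{p-1}Y)$ is $(c-j)$-connected. Each homotopy equalizer lowers connectivity by at most one. So the map on equivariant mapping spaces is onto on $\pi_0$ for $\mathbb N^2$ when $j\le c-2$, and for the free monoid when $j=c-1$. This gives the required lifts. Take $V=V^c$. ∎

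## 4. Proof of Theorem A

If $p=2$, then $n_R(d)=2d$, and the theorem is the classical construction of a framed thickening by general position [W2]. The case $R=\mathbb Q$ follows from the case $R=\mathbb Z[1/(d-2)!]$.

So assume that $p$ is odd. Put
$$r=1+\Big\lceil\frac{d-2}{p-1}\Big\rceil,\qquad m=d+r,\qquad n=m+1=n_R(d).$$
Then $2\le r\le m-3$, $\ m-2\le c$, and $n\geq 6$. We may assume that $K$ has one vertex and based attaching maps. Let $B=K^{(d-1)}$ and $\pi=\pi_1B=\pi_1K$.

### Step 1. A geometric piece of the boundary

Let $U_0$ be a boundary connected sum of copies of $S^1\times D^{m-3}$, one for each $1$-cell $\beta$ of $K$, and copies of $S^{d-1}\times D^{r-1}$, one for each $d$-cell $\alpha$. Map $U_0$ to $B$ using the $1$-cells and the attaching maps of the $d$-cells.

Put $U=U_0\times D^2$, mapped to $B$ through $U_0$. Its boundary is
$$J=\partial U=\big(\#_\beta\, S^1\times S^{m-2}\big)\ \#\ \big(\#_\alpha\, S^{d-1}\times S^r\big).$$
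Let $L=\bigvee_\beta S^1\vee\bigvee_\alpha S^{d-1}$ be a spine of $U_0\times\{1\}\subset J$. The inclusion $L\to U$ is a homotopy equivalence.

Up to homotopy, $J$ is obtained from
$$J^\circ=L\vee\bigvee_\alpha S^r\vee\bigvee_\beta S^{m-2}$$
by attaching one $(m-1)$-cell. With suitable orientations, its attaching map is
$$\omega=\sum_\beta(t_\beta\cdot y_\beta-y_\beta)+\sum_\alpha[a_\alpha,b_\alpha].\tag{5}$$
Here $t_\beta,y_\beta,a_\alpha,b_\alpha$ are the spheres of dimensions $1,\ m-2,\ d-1,\ r$ respectively.

Form an $n$-manifold $W$ from $U\times[0,1]$ by attaching $d$-handles along the product-framed core $(d-1)$-spheres of $U\times\{1\}$. It is orientable and homotopy equivalent to a graph, so it is parallelizable. We have
$$K\simeq W\cup_UB,\qquad \partial W=U\cup_JU',$$
where $U=U\times\{0\}$. The manifold $U'$ is a boundary connected sum of copies of $S^1\times D^{m-1}$ and $D^d\times S^r$. In particular, $\pi_1J\to\pi_1U'$ is an isomorphism.

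### Step 2. The rest of the boundary, stably

Put $\mathcal E=\Sigma^m[B,U]^\vee$. The object $[B,U]=[B,L]$ has cells in dimensions $2,\dots,d$. So $\mathcal E$ has cells in dimensions $r,\dots,m-2$.

Let $V,\phi_1,\phi_2$ be given by Proposition 4, and put $Y=V(b)$. Let $C$ and $Z$ be the total spaces of the fibrations over $B$ defined by $V$ and $QV$. Using the section and a mapping cylinder, regard $B\subset C\subset Z$. Then $\pi_1C=\pi$ and $\pi_{j+1}(Z,C)=\pi_j\Phi$.

By (2), the dual of the connecting map $[B,U]\to\Sigma[U]$ gives a map
$$u:[U,J]\to\Sigma\mathcal E$$
with cofibre $\Sigma^n[B]^\vee$. Since $[U,J]\simeq\Sigma[J,L]$, we may desuspend $u$ and localize to get $[J,L]\to\mathcal E_R=\Sigma^\infty V$. Its adjoint is a map over $B$,
$$v:(J,L)\to(Z,B).$$

We record two properties of $v$.

**(i)** *The classes $v_*b_\alpha$ lie in $\pi_rQY=\pi_rY$ and generate it as an $R\pi$-module.*

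They lie in the fibre because $b_\alpha$ is null in $U$. The cofibre of $[J,L]\to\mathcal E$ is $\Sigma^m[B]^\vee$, whose cells have dimension at least $r+1$. So this map is onto on $\pi_r$ of fibres. The bottom cells of $[J,L]$ are the $b_\alpha$, which proves (i).

**(ii)** *For $t=1,2$ there is a self-map $\psi_t$ of $J$ over $B$, fixing $L$, that acts on $[J,L]$ by $\lambda_t$. It satisfies $v\psi_t\simeq(Q\phi_t)v$ rel $L$.*

Take the restriction of $\mathrm{id}\times(z\mapsto z^{\lambda_t})$ on $U_0\times D^2$. It acts by $\lambda_t$ on
$$\Sigma[J,L]\simeq[U,J]=[U_0,\partial U_0]\wedge(D^2/S^1).$$
Both composites in (ii) are therefore adjoint to $\lambda_t$ times the map $[J,L]\to\mathcal E_R$.

### Step 3. The map $v:J\to Z$ is homotopic to a map into $C$

First work rel $L$. The cells of $(J,L)$ have dimensions $r$, $m-2$ and $m-1$. The pair $(Z,C)$ is $(2r-1)$-connected, so $\pi_r(Z,C)=\pi_{r+1}(Z,C)=0$. Hence $v$ compresses into $C$ on the $r$-cells, uniquely up to homotopy.

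It follows that the obstruction
$$o_{m-2}\in H^{m-2}(J,L;\pi_{m-3}\Phi)$$
depends only on the homotopy class of $v$ rel $L$. If it vanishes, the same is true of the next obstruction
$$o_{m-1}\in H^{m-1}(J,L;\pi_{m-2}\Phi),$$
because changing the compression on the $(m-2)$-cells changes the obstruction cocycle by a coboundary.

By (ii) and naturality, each of these classes satisfies
$$\phi_{t*}o=\psi_t^*o=\lambda_to .$$
By Lemma 3(b), the image of $o_{j+1}$ in $H^{j+1}(J,L;\pi_j\Phi/I_j)$ is killed by both $a(\lambda_1)$ and $a(\lambda_2)$. By (4), this image is zero.

Since $m-3<c$, Lemma 3(a) gives $o_{m-2}=0$. If $m-2<c$, it also gives $o_{m-1}=0$, and Step 3 is finished.

Suppose now that $m-2=c$, so that $c-r+1=d-1$. We may assume $v(J^\circ)\subset C$. From now on we allow homotopies that move $L$.

The manifold $J$ is closed and orientable, and $\pi_1J\to\pi$ is onto. So the remaining obstruction group $H^{m-1}(J;\pi_c\Phi)$ is the group of coinvariants $(\pi_c\Phi)_\pi$. We have shown that the obstruction comes from $I_c$. Lemma 3(c) writes it as a sum of products $[w,x]$. In the coinvariants, $[w,\gamma x]=[\gamma^{-1}w,x]$ for $\gamma\in\pi$. By (i), we can therefore write
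$$o_{m-1}=\sum_\alpha[w_\alpha,v_*b_\alpha],\qquad w_\alpha\in\pi_{d-1}\Phi=\pi_d(Z,C).\tag{6}$$

We claim that for any $\alpha$ and any $w\in\pi_d(Z,C)$, a homotopy of $v$ changes the obstruction by $\pm[w,v_*b_\alpha]$ and leaves all the classes $v_*b_{\alpha'}$ unchanged. The sign is independent of $w$.

Consider the pair $(J\vee D^d,\ J^\circ\vee S^{d-1})$. Let $\delta$ be the relative class of $D^d$, let $\sigma=\partial\delta$, and let $\tau$ be the relative class of the top cell of $J$. Inside $J^\circ\vee D^d$, the inclusion of $J^\circ$ is homotopic to the map that sends $a_\alpha$ to $a_\alpha+\sigma$ and fixes the other spheres. Extend this homotopy over $J$. It ends at a map
$$\kappa:(J,J^\circ)\to(J\vee D^d,\ J^\circ\vee S^{d-1}).$$

By (5), $\kappa_*\omega=\omega+[\sigma,b_\alpha]$. So for the appropriate sign, the element $\kappa_*\tau-\tau\mp[\delta,b_\alpha]$ has zero boundary. It therefore comes from $\pi_{m-1}(J\vee D^d)=\pi_{m-1}J$, and hence lies in the direct summand $\pi_{m-1}(J,J^\circ)$. The retraction onto this summand, given by collapsing $D^d$, kills it. Thus
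$$\kappa_*\tau=\tau\pm[\delta,b_\alpha].$$
The map $(v\vee w)\kappa$ is homotopic to $v$ and has the obstruction stated in the claim.

Use the claim to cancel the terms of (6) one at a time. The obstruction then vanishes, and $v$ is homotopic to a map $g:J\to C$.

### Step 4. Gluing

Projecting the homotopy of Step 3 to $B$ makes $g$ a map over $B$, homotopic to $v$ over $B$. So we obtain a map of homotopy pushouts
$$X:=U'\cup_JC\ \longrightarrow\ W\cup_UB\simeq K .$$
It is a $\pi_1$-isomorphism by van Kampen's theorem.

The composite $[B,C]\to\Sigma[C]\to\Sigma\Sigma^\infty V=\Sigma\mathcal E_R$ is an equivalence. By naturality of connecting maps, it identifies the map $[U,J]\to[B,C]$ induced by $g$ with $u$ followed by localization.

Now push forward to $K$. The object $[K,X]$ is the pushout of
$$[W,U']\leftarrow[U,J]\to[B,C].$$
By (2) and the definition of $u$, after localization this diagram is, up to signs, $\Sigma^n$ of the dual of
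$$[W,U]\to\Sigma[U]\leftarrow[B,U].$$
Since $[W,U]\oplus[B,U]=[K,U]$, the pullback of the last diagram is the fibre of $[K,U]\to\Sigma[U]$. That fibre is $[K]$.

Hence $[K,X]_R\simeq\Sigma^n[K]^\vee_R$, and Lemma 2 completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Let $p$ be any prime, let $k$ be $\mathbb Z_{(p)}$ or $\mathbb F_p$, and let $F$ be a finitely generated nonabelian free group with Cayley tree $T$.

The dualizing module $D_1=H^1_c(T;k)$ is the module of locally constant functions $\partial T\to k$ modulo constants. It is free over $k$. The dualizing module of $F^d$ is the external tensor power $D_d=D_1^{\boxtimes d}$.

The complex $C_c^{d-*}(T^d;k)$ is a finite free resolution of $D_d$, dual to the cellular resolution of $k$. This gives the usual isomorphisms
$$H^j(F^d;A)\cong H_{d-j}(F^d;D_d\otimes A),\qquad \mathrm{Ext}^j_{kF^d}(D_d,A)\cong H_{d-j}(F^d;A).\tag{7}$$

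### Two lemmas

Call a functor $\Theta$ from free $k$-modules to abelian groups *admissible* if $\Theta(0)=0$ and every element of every $\Theta(E)$ comes from a finitely generated free module mapping to $E$. We do not require $\Theta$ to be additive.

**Lemma 5.** If $\Theta$ is admissible, then $H^j(F^d;\Theta(D_d))=0$ for $j<d$.

*Proof.* First let $d=1$, and let $x\in\Theta(D_1)$ be invariant. Write $x=\Theta(f)y$, where $f:E\to D_1$ and $E$ is finitely generated. The functions in $f(E)$ are constant on the pieces of some finite clopen partition of $\partial T$.

Fix a generator $a\in F$. In each piece choose a point not fixed by $a$, and let $\rho:\partial T\to\partial T$ collapse each piece to its chosen point. Then $\rho^*f=f$. For large $N$, the element $a^{-N}$ moves all the chosen points into a single piece, so $\rho^*a^Nf=0$. Hence
$$x=\Theta(\rho^*)x=\Theta(\rho^*)a^Nx=\Theta(\rho^*a^Nf)y=0 .$$

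For $d>1$, apply this case to the functor $\Theta(-\otimes D_{d-1})$. The Hochschild–Serre spectral sequence then gives
$$H^j(F^d;\Theta(D_d))\cong H^{j-1}(F^{d-1};\Theta'(D_{d-1})),$$
where $\Theta'(E)=H^1(F;\Theta(D_1\otimes E))$. The functor $\Theta'$ is a quotient of a finite sum of copies of $\Theta(D_1\otimes-)$, so it is admissible. Conclude by induction. ∎

For $i\ge2$, Lemma 5 and (7) give
$$H_j(F^d;D_d^{\otimes i})=0\quad(j>0),\qquad \mathrm{Ext}^j_{kF^d}(D_d,D_d^{\otimes i})=0\quad(j<d).\tag{8}$$

Below, $[s]$ denotes the shift of a chain complex up by $s$.

**Lemma 6.** Let $k=\mathbb F_p$ and $G=F^e$. Let $\widehat Y\to Y$ be a regular $G$-cover, and let $\iota:C_*(\widehat Y;k)\to D_e[s]$ be an equivariant chain map. If the induced map $H_{e+s}(Y;k)\to H_e(G;D_e)=k$ is nonzero, then $e\le(p-1)s$.

*Proof.* Put $j=e+s$ and $\mathcal P=C_c^{e-*}(T^e;k)$. Lift $\iota$ to an equivariant chain map into $\mathcal P[s]$. The augmentation of the top term $\mathcal P_e=kG$ is an equivariant chain map $\varepsilon:\mathcal P[s]\to k[j]$. It induces the isomorphism $H_e(G;D_e)\cong k$. So the class $x=[\varepsilon\iota]\in H^j(Y;k)$ is nonzero on some $j$-cycle $z$.

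Let $\mathcal W$ be the standard free resolution of $k$ over the cyclic group $C_p$. Take a natural $C_p$-equivariant diagonal approximation
$$\mathcal W\otimes C_*(\widehat Y)\to C_*(\widehat Y)^{\otimes p}.$$
By naturality it is also $G$-equivariant. Compose it with $\iota^{\otimes p}$, take $G$-coinvariants, and restrict to $\mathcal W\otimes z$. We obtain $C_p$-equivariant chain maps
$$\mathcal W[j]\longrightarrow\big(\mathcal P[s]^{\otimes p}\big)_G\xrightarrow{\ \varepsilon^{\otimes p}\ }k[pj].$$

The composite represents the class in $H^{(p-1)j}(C_p;k)$ obtained by evaluating Steenrod's total $p$th power of $x$ on $z$. The identity $P^0=\mathrm{id}$, or $Sq^0=\mathrm{id}$ for $p=2$, says that this class is $x(z)$ times a generator [SE, Chapter VII]. So it is nonzero.

The middle complex has homology $H_{*-ps}(G;D_e^{\otimes p})$, which by (8) lies only in degree $ps$. The source $\mathcal W[j]$ is free and begins in degree $j$. If $j>ps$, the first map would be equivariantly null-homotopic. Hence $j\le ps$, that is, $e\le(p-1)s$. ∎

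### Reductions

Let $M$ be a compact $R$-aspherical manifold with fundamental group $F_2^d$. It has the homotopy type of a finite complex.

If $R\ne\mathbb Q$, then $M$ is $\mathbb Z_{(p)}$-aspherical for the least noninvertible prime $p$. If $R=\mathbb Q$, the algebraic mapping cone of $M\to BF_2^d$ is a finite free $\mathbb Z[F_2^d]$-complex that becomes contractible over $\mathbb Q$. A contraction involves finitely many denominators, so $M$ is $\mathbb Z_{(p)}$-aspherical for large $p$. In both cases it suffices to treat $R=\mathbb Z_{(p)}$.

Suppose $\dim M<n_R(d)$. After multiplying by a cube, we may assume $\dim M=d+r+1$, where now
$$r=\Big\lceil\frac{d-2}{p-1}\Big\rceil\ge1 .$$
After passing to a finite cover, we may assume that $M$ is orientable with fundamental group $\Gamma=F^d$. Duality gives isomorphisms of $\Gamma$-modules
$$\widetilde H_i(\partial\widetilde M;k)\cong H^{d+r-i}(\Gamma;k\Gamma)=\begin{cases}D_d,&i=r,\\0,&i\ne r.\end{cases}\tag{9}$$
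Write $D$ for $D_d$ over $\mathbb F_p$. We derive a contradiction in two cases.

### The case $r=1$

By (9), $\partial\widetilde M$ is connected. So there is an extension
$$1\to N\to\pi_1\partial M\to\Gamma\to1,$$
with $H_1(N;\mathbb F_p)=D$. Hopf's theorem gives $H_2(N;\mathbb F_p)=0$.

Let $I\subset\mathbb F_pN$ be the augmentation ideal, and let $N_i=N\cap(1+I^i)$ be the Zassenhaus filtration. Choose a map from a free group to $N$ that is an isomorphism on $H_1(-;\mathbb F_p)$. By Stallings's theorem [St2], it is an isomorphism modulo each term of the lower $p$-central series. It is therefore an isomorphism modulo each term of the Zassenhaus filtration.

The description of this filtration for free groups [La] now gives two natural identifications. First, $I^i/I^{i+1}=D^{\otimes i}$. Second, $N_i/N_{i+1}$ is the degree $i$ part of the free restricted Lie algebra on $D$.

Since $d\ge3$, Lemma 5 gives $H^2(\Gamma;N_i/N_{i+1})=0$. Lifting one step at a time, we split $\pi_1\partial M/N_{p+1}\to\Gamma$. Thus $\Gamma$ acts by conjugation on $I/I^{p+1}$. By (8), $\mathrm{Ext}^1_{\mathbb F_p\Gamma}(D,I^2/I^{p+1})=0$. So the projection $I/I^{p+1}\to D$ has an equivariant linear section $\sigma$.

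Write $\bar g\in D$ for the class of $g\in N$. Define a linear map
$$\theta:I\to D^{\otimes p},\qquad \theta(g-1)=\bar g^{\otimes p}.$$
It kills $I^{p+1}$, because the $(p+1)$-fold differences of a polynomial map of degree $p$ vanish. The composite $\theta\sigma:D\to D^{\otimes p}$ is equivariant, so it is zero by (8).

On the other hand, every linear form $\chi:D\to\mathbb F_p$ satisfies
$$\chi^{\otimes p}\theta(g-1)=\chi(\bar g)^p=\chi(\bar g).$$
Hence $\chi^{\otimes p}\theta\sigma=\chi$ for all $\chi$. Since $D\ne0$, this is a contradiction.

### The case $r\ge2$

Put $s=r-1$ and $e=(p-1)s+1$. The definition of $r$ gives $2\le e\le d-2$.

Let $V$ be the Bousfield–Kan $\mathbb Z_{(p)}$-completion of $\partial\widetilde M$. It inherits a $\Gamma$-action. Since $H_1(\partial\widetilde M;\mathbb Z_{(p)})=0$, the space $V$ is simply connected and $p$-local, with the same $\mathbb Z_{(p)}$-homology as $\partial\widetilde M$ [BK, VII.3.2]. By (9), $V$ is equivalent to a wedge of $p$-local $r$-spheres.

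The functor $H_r$ is an equivalence from the homotopy category of such wedges to the category of free $\mathbb Z_{(p)}$-modules. So $\pi_jV=\Theta_j(D_d)$ as a $\Gamma$-module, for a functor $\Theta_j$. This functor is admissible because spheres are compact.

By Lemma 5, the obstruction groups $H^{j+1}(\Gamma;\pi_jV)$ vanish for $j+1<d$. Thus $V_{h\Gamma}\to B\Gamma$ has a section over the $(d-1)$-skeleton of the product of roses $B\Gamma$. This skeleton contains $BF^e\times BF$.

Use the section to form the fibrewise loop space over $BF^e\times BF$. Let $Y$ be its pullback to the cover $B_0=BF^e\times T$. Then $Y\to B_0$ has fibre $\Omega V$, a section, and an action of the deck group $F$.

By the Bott–Samelson theorem, $H_*(\Omega V;\mathbb F_p)$ is the tensor algebra on $D$ placed in degree $s$. This identification is equivariant because the monodromy acts by loop maps. So the Serre spectral sequence for $H_*(Y,B_0;\mathbb F_p)$ is $F$-equivariant, and its only nonzero rows are
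$$E^2_{a,\,is}=H_a(F^e;D^{\otimes i}),\qquad i\ge1 .$$

As an $F^e$-module, $D$ is a direct sum of copies of $D_e$. By (8), the rows with $i\ge2$ are concentrated in column $0$. Since $s+e-1=ps$, the only possible nonzero differential on $E^2_{e,s}$ is
$$d^e:H_e(F^e;D)\to H_0(F^e;D^{\otimes p}).$$
For the same reason, no earlier differential changes its target.

As $F$-modules, the source is a direct sum of copies of $D_1$, and the target is a direct sum of copies of $D_1^{\otimes p}$. By (8), $\mathrm{Hom}_F(D_1,D_1^{\otimes p})=0$. So $d^e=0$, and the edge map
$$H_{e+s}(Y;\mathbb F_p)\twoheadrightarrow H_{e+s}(Y,B_0;\mathbb F_p)\to H_e(F^e;D)$$
is onto.

Let $\widehat Y$ be the $F^e$-cover of $Y$. The edge map is induced by the equivariant chain map $C_*(\widehat Y;\mathbb F_p)\to D[s]$ that maps the chains relative to the section to their lowest homology module. Compose this with a projection $D\to D_e$ onto a summand. Lemma 6 then gives $e\le(p-1)s$, contrary to the definition of $e$. This proves Theorem B. ∎

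## 6. Two applications

The first application requires no finite classifying space.

**Corollary C.** Let $\Gamma$ be finitely presented, and let $d\ge3$. Suppose $R$ has a resolution of length at most $d$ by finitely generated free $R\Gamma$-modules. Then $\Gamma$ is the fundamental group of a compact $R$-aspherical manifold of dimension $n_R(d)$.

*Proof.* Apply Lemma 1 to $B\Gamma$, and then Theorem A. ∎

The second shows that Avramidi's counterexample to the rational Singer conjecture exists after inverting only the prime $2$.

**Corollary D.** There is a closed $\mathbb Z[1/2]$-aspherical manifold of dimension at most $7$ with a nonzero $L^2$-Betti number outside the middle dimension.

*Proof.* If the Singer conjecture fails in some dimension below $7$, we are done. Assume that it holds in those dimensions.

Theorem A gives a compact $\mathbb Z[1/2]$-aspherical $7$-manifold $M$ with fundamental group $F_2^4$. It has $b_4^{(2)}(M)=1$. Let $M'$ be a closed manifold obtained from $M$ by Davis's reflection group construction. Davis's homology formula [D, Theorem 8.1.6] shows that $M'$ is $\mathbb Z[1/2]$-aspherical.

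Under our assumption, the argument of Okun and Schreve [OS], in the form proved in [Av, §5] for arbitrary compact $M$, gives $b_4^{(2)}(M')\ge b_4^{(2)}(M)>0$. ∎

## References

[An] G. A. Anderson, *Surgery with Coefficients*, Lecture Notes in Math. 591, Springer, 1977.

[Av] G. Avramidi, Rational manifold models for duality groups, *Geom. Funct. Anal.* 28 (2018). Section numbers refer to arXiv:1506.06293.

[BK] A. K. Bousfield and D. M. Kan, *Homotopy Limits, Completions and Localizations*, Lecture Notes in Math. 304, Springer, 1972.

[BKK] M. Bestvina, M. Kapovich and B. Kleiner, Van Kampen's embedding obstruction for discrete groups, *Invent. Math.* 150 (2002).

[D] M. W. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton Univ. Press, 2008.

[G] T. Goodwillie, Calculus II, *K-Theory* 5 (1992); Calculus III, *Geom. Topol.* 7 (2003).

[He] G. Heuts, Goodwillie approximations to higher categories, *Mem. Amer. Math. Soc.* 272 (2021); arXiv:1510.03304.

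[Hi] P. J. Hilton, On the homotopy groups of the union of spheres, *J. London Math. Soc.* 30 (1955).

[Jo] B. Johnson, The derivatives of homotopy theory, *Trans. Amer. Math. Soc.* 347 (1995).

[K1] J. R. Klein, The dualizing spectrum of a topological group, *Math. Ann.* 319 (2001).

[K2] J. R. Klein, A relative Euclidean thickening, arXiv:2607.29631.

[La] M. Lazard, Sur les groupes nilpotents et les anneaux de Lie, *Ann. Sci. École Norm. Sup.* 71 (1954).

[MS] J. P. May and J. Sigurdsson, *Parametrized Homotopy Theory*, Amer. Math. Soc., 2006.

[OS] B. Okun and K. Schreve, The $L^2$-(co)homology of groups with hierarchies, *Algebr. Geom. Topol.* 16 (2016).

[SE] N. E. Steenrod and D. B. A. Epstein, *Cohomology Operations*, Princeton Univ. Press, 1962.

[St1] J. Stallings, *The embedding of homotopy types into manifolds*, Princeton notes, 1965.

[St2] J. Stallings, Homology and central series of groups, *J. Algebra* 2 (1965).

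[Su] D. Sullivan, Infinitesimal computations in topology, *Publ. Math. IHÉS* 47 (1977).

[TW] L. Taylor and B. Williams, Local surgery: foundations and applications, in *Algebraic Topology, Aarhus 1978*, Lecture Notes in Math. 763, Springer, 1979.

[W1] C. T. C. Wall, Finiteness conditions for CW-complexes, *Ann. of Math.* 81 (1965).

[W2] C. T. C. Wall, Classification problems in differential topology IV: Thickenings, *Topology* 5 (1966).

[W3] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., Amer. Math. Soc., 1999.
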